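# Cocompact actions on Euclidean space and Brown's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is $\varepsilon>0$ such that, for every sufficiently large $n$, some virtually torsion-free group $\Gamma$ acts properly and cocompactly on $\mathbb R^n$ and has no classifying space for proper actions of dimension less than $(1+\varepsilon)n$. So the strong form of Brown's question has a negative answer for virtual Poincaré duality groups. The main tool is a theorem which thickens a finite complex to a manifold in small codimension, provided that the complex has small dimension away from one large prime.

## 1. Introduction

A model for $\underline E\Gamma$ is a $\Gamma$-CW-complex with finite stabilizers in which every finite subgroup has a contractible fixed point set. We write $\underline{\mathrm{gd}}\,\Gamma$ for the least dimension of a model and $\underline{\mathrm{cd}}\,\Gamma$ for its algebraic counterpart, the Bredon cohomological dimension. A virtually torsion-free group satisfies
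$$\mathrm{vcd}\,\Gamma\le\underline{\mathrm{cd}}\,\Gamma\le\underline{\mathrm{gd}}\,\Gamma ,$$
and in 1979 Brown asked when a model of dimension $\mathrm{vcd}\,\Gamma$ exists [7]. Leary and Nucinkis found the first groups for which it does not [15], and Leary and Petrosyan found such groups with a cocompact $\underline E\Gamma$ [16].

The question is of particular interest when $\Gamma$ is a finite extension of the fundamental group of a closed aspherical $n$-manifold. In connection with Nielsen realization one asks for a cocompact manifold model for $\underline E\Gamma$, and an $n$-dimensional model is the first requirement. Lück takes this route in [17], where he obtains $n$-dimensional models under hypotheses which make the singular set discrete. Manifold models need not exist, by work of Davis and Leary [10] and of Block and Weinberger [6], but their obstructions come from finiteness properties and from surgery, not from dimension.

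The groups of [15] and [16] can be embedded in virtual Poincaré duality groups by the reflection group trick. However, they satisfy $\underline{\mathrm{gd}}\le\frac32\mathrm{vcd}$, whereas thickening a complex to a manifold by general position doubles its dimension, so the gap is lost. We show that a gap can be kept.

**Theorem A.** *There is $\varepsilon>0$ such that for every sufficiently large $n$ there is a virtually torsion-free group $\Gamma$, acting properly and cocompactly on $\mathbb R^n$ by PL homeomorphisms, with*
$$\underline{\mathrm{gd}}\,\Gamma\ \ge\ \underline{\mathrm{cd}}\,\Gamma\ \ge\ (1+\varepsilon)\,n .$$
*Moreover, $\Gamma$ has a cocompact model for $\underline E\Gamma$.*

A torsion-free subgroup of finite index in $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold, so $\Gamma$ is a virtual Poincaré duality group and $\mathrm{vcd}\,\Gamma=n$. As far as we know, no virtual Poincaré duality group with $\underline{\mathrm{gd}}>\mathrm{vcd}$ was known before.

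To avoid doubling the dimension we prove the following result in Section 3. Throughout the paper manifolds are PL and may have boundary, and $\ell$ denotes a prime.

**Theorem B.** *Let $K$ be a finite connected complex of dimension at most $d$ with fundamental group $\pi$, and assume that $H^i(K;\mathbb Z[1/\ell]\pi)=0$ for $i>e$. Let $\tau$ be a stable PL bundle over $K$. If*
$$n\ge\max\{6,\ d+4,\ 2e+5\}\qquad\text{and}\qquad \ell\,(n-d-2)\ge n+1,$$
*then $K$ is homotopy equivalent to a compact $n$-manifold with stable tangent bundle $\tau$.*

The closest earlier result is Avramidi's theorem that a duality group of dimension $d>2$ with a finite classifying space is the fundamental group of a rationally aspherical $(d+3)$-manifold [3]. As he does, we first build the homotopy type of the boundary and then use surgery. In Theorem B the manifold has the prescribed integral homotopy type.

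Theorem B does not handle group actions with fixed points. In Section 4 we get around this by gluing two manifolds. The first carries all the fixed points and is acyclic away from $\ell$. The second carries a free action and is acyclic modulo $\ell$. Their union has the homotopy type of a join, which is contractible.

We say that a group $\Lambda$ is *of type $(r,e)_\ell$* if it has a finite simplicial classifying space $B$ of dimension at most $r$, with a subcomplex $B_0$ of dimension at most $e$ whose preimage $\widetilde B_0$ in the universal cover $\widetilde B$ is $\mathbb Z[1/\ell]$-acyclic.

**Theorem C.** *Let $H$ act properly and cocompactly on a contractible $p$-manifold $N$. Let $Z$ be a free cocompact $\mathbb F_\ell$-acyclic $H$-complex of dimension $z\ge1$ which admits an $H$-map to the part of $\partial N$ where the action is free. Let $\Lambda$ be of type $(r,e)_\ell$. If*
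$$n\ge\max\{p+2e+1,\ 2(z+e)+6,\ z+r+5\}\qquad\text{and}\qquad\ell\,(n-z-r-3)\ge n,$$
*then $H\times\Lambda$ acts properly and cocompactly on a contractible $n$-manifold.*

When $r$ and $\ell$ are large, the factor $H$ therefore contributes little more than $z$ to the dimension of the manifold, although it can contribute much more to the Bredon dimension. This requires groups $\Lambda$ with $r$ well above $2e$, which we construct in Section 2. In Section 5 we prove Theorem A by applying Theorem C to powers of a group of Leary and Petrosyan.

## 2. Coset posets of small dimension away from a prime

In this section we construct groups of type $(r,e)_\ell$ with $e/r$ arbitrarily small and with non-zero homology modulo $\ell$ in degree $r$. The Coxeter group examples of Bestvina and Mess [5] give the ratio $2/3$, which is not enough for us. We improve it by iterating the composition of simplicial complexes studied in [4], in the way that composition of Boolean functions is used in [19].

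Topological properties of a poset refer to its geometric realization. We use Quillen's fibre lemma [21]: a map of posets $f$ is a homotopy equivalence if all the fibres $\{x: f(x)\le y\}$ are contractible, and it is a $\mathbb Z[1/\ell]$-homology equivalence if they are all $\mathbb Z[1/\ell]$-acyclic. The same holds with $\ge$ in place of $\le$. Families of sets are ordered by inclusion, and we put $\overline{\mathcal A}=\mathcal A\smallsetminus\{\varnothing\}$.

Let $J$ be a triangulation of the space obtained by attaching a disc to a circle by a map of degree $\ell$. Thus $J$ is $\mathbb Z[1/\ell]$-acyclic and $H_2(J;\mathbb F_\ell)\ne0$. Let $I$ be its vertex set, $\mu=|I|$, and $\mathcal J$ its family of faces, including $\varnothing$.

Let $V_0$ be a point and $V_k=I\times V_{k-1}$. For $S\subseteq V_k$ and $i\in I$ put
$$S_i=\{v:(i,v)\in S\},\qquad \rho(S)=\{i: S_i=V_{k-1}\}.$$
Define families $\mathcal M_k\subseteq\mathcal L_k$ of proper subsets of $V_k$ by $\mathcal L_0=\mathcal M_0=\{\varnothing\}$ and
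$$\begin{aligned}
\mathcal L_k&=\{S:\ \rho(S)\in\mathcal J,\ \ S_i\in\mathcal L_{k-1}\text{ for }i\notin\rho(S)\},\\
\mathcal M_k&=\{S:\ \rho(S)\in\overline{\mathcal J},\ \ S_i\in\mathcal M_{k-1}\text{ for }i\notin\rho(S)\}.
\end{aligned}$$
By induction, $\mathcal L_k$ contains $\varnothing$ and is closed under intersections. Put $r_0=e_0=0$ and
$$r_k=3+\mu\,r_{k-1},\qquad e_k=2+(\mu-1)\,e_{k-1}.$$
Then $e_k/r_k\to0$.

**Lemma 2.1.** *For every $k$:*

i) *$\dim\mathcal L_k\le r_k$ and $\dim\mathcal M_k\le e_k$;*

ii) *for each $S\in\mathcal L_k$, the poset $(\mathcal M_k)_{\ge S}=\{T\in\mathcal M_k:T\supseteq S\}$ is $\mathbb Z[1/\ell]$-acyclic;*

iii) *$H_{r_k}(\mathcal L_k,\overline{\mathcal L}_k;\mathbb F_\ell)\neq0$.*

*Proof.* All three statements are clear for $k=0$, and we use induction.

i) In a chain in $\mathcal L_k$ at most three steps change $\rho$. Each of the other steps strictly increases some $S_i$ within $\mathcal L_{k-1}$. In a chain in $\mathcal M_k$ at most two steps change $\rho$, and some $S_i$ equals $V_{k-1}$ throughout.

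ii) The map $\rho$ sends $(\mathcal M_k)_{\ge S}$ to the poset of non-empty faces $\sigma\supseteq\rho(S)$. This poset is a cone if $\rho(S)\ne\varnothing$ and is a subdivision of $J$ otherwise, so it is $\mathbb Z[1/\ell]$-acyclic. The map $T\mapsto T\cup(\sigma\times V_{k-1})$ is a deformation retraction of the fibre $\{T:\rho(T)\subseteq\sigma\}$ onto a copy of
$$\prod_{i\notin\sigma}(\mathcal M_{k-1})_{\ge S_i},$$
which is $\mathbb Z[1/\ell]$-acyclic by induction. The fibre lemma gives the claim.

iii) The members of $\overline{\mathcal L}_k$ with $\rho=\varnothing$ form the poset $\mathcal A$ obtained from $(\mathcal L_{k-1})^I$ by deleting the least element. Its realization is the join of $\mu$ copies of $\overline{\mathcal L}_{k-1}$ [21, Proposition 1.9]. Let $\mathcal A*\overline{\mathcal J}$ be the poset with $\mathcal A$ placed below $\overline{\mathcal J}$. Map $\overline{\mathcal L}_k$ to it by the identity on $\mathcal A$ and by $\rho$ elsewhere. The fibres over $\mathcal A$ are cones. The fibre over $\sigma\in\overline{\mathcal J}$ is contractible because
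$$S\ \subseteq\ S\cup(\sigma\times V_{k-1})\ \supseteq\ \sigma\times V_{k-1}.$$
So $\overline{\mathcal L}_k\simeq(\overline{\mathcal L}_{k-1})^{*\mu}*J$, which has non-zero reduced $\mathbb F_\ell$-homology in degree $\mu r_{k-1}+2=r_k-1$. As $\mathcal L_k$ is a cone, the claim follows. $\square$

To turn these families into groups we need finite groups whose cosets form no short cycles. Groups of this kind were constructed by Januszkiewicz and Świątkowski [13] and by Otto [20]. We include a proof, by Otto's method, of the form that we need.

**Lemma 2.2.** *For each finite set $V$ there is a finite group $P$, generated by involutions $s_v$ $(v\in V)$, with the following properties. Here $P_S=\langle s_v:v\in S\rangle$, and a special coset is a left coset of some $P_S$.*

i) *There is a retraction $P\to P_S$ which kills $s_v$ for $v\notin S$. Consequently $P_S\cap P_T=P_{S\cap T}$.*

ii) *Special cosets which intersect pairwise have a common element.*

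iii) *For $j=4,5$ there are no special cosets $C_1,\dots,C_j$ such that two of them intersect exactly when their indices are consecutive modulo $j$.*

*Proof.* Let $F_S$ be the free product of the groups $\langle s_v\rangle\cong\mathbb Z/2$ for $v\in S$. By induction on $|S|$ we define finite quotients $P_S$ of $F_S$ such that, for $U\subseteq S$, the inclusion and the retraction $F_U\to F_S\to F_U$ induce homomorphisms $P_U\to P_S\to P_U$. Then $P=P_V$ satisfies i). For $|S|\le1$ put $P_S=F_S$.

Let $|S|\ge2$. An *$S$-string of length $j$* is made from proper subsets $T_1,\dots,T_j$ of $S$ and free transitive right $P_{T_i}$-sets $C_i$. For each $i<j$, one $P_{T_i\cap T_{i+1}}$-orbit in $C_i$ is identified equivariantly with one in $C_{i+1}$. We require that, for $1<i<j$, the two orbits used in $C_i$ are disjoint. Thus a point of the string lies in one $C_i$ or in two consecutive ones. Let $s_v$ act on a point as it does in any $C_i$ which contains the point and has $v\in T_i$, and let it fix the point if there is no such $C_i$. This defines an action of $F_S$. Let $P_S$ be the quotient of $F_S$ by the common kernel of its actions on the $S$-strings of length at most $5$. It is finite.

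Let $U\subsetneq S$. The string of length one with $T_1=U$ gives the homomorphism $P_S\to P_U$. To get $P_U\to P_S$ we must show that $F_U$ acts through $P_U$ on each of its orbits $\Omega$ in an $S$-string of length at most $5$. We may assume $|U|\ge2$.

Call a $P_{T_i\cap U}$-orbit in $C_i$ a *piece*. By the formula for intersections in $P_{T_i}$, a piece in $C_i$ meets $C_{i\pm1}$ in at most one $P_{T_i\cap T_{i\pm1}\cap U}$-orbit. So $\Omega$ is a union of pieces, one from each of some consecutive $C_i$. If $U\subseteq T_i$ for one of these indices, that piece is $F_U$-invariant, and $\Omega$ is a free transitive $P_U$-set. Otherwise $\Omega$ is a $U$-string of length at most $5$. In both cases $F_U$ acts through $P_U$.

For ii), consider first three cosets. After a translation they are $C=gP_R$, $P_S$ and $P_T$. Take $x\in C\cap P_S$ and $y\in C\cap P_T$, and let $\phi$ be the retraction onto $P_S$. As $x^{-1}y\in P_R$, we have $x^{-1}\phi(y)\in P_{R\cap S}$. So $\phi(y)$ lies in $C$, and it also lies in $P_{S\cap T}$. The general case follows by induction, intersecting all the cosets with the last one.

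For iii), suppose that such cosets $C_i=g_iP_{T_i}$ exist. Then each $T_i$ is a proper subset of $V$, and $|V|\ge2$. Gluing disjoint copies of the $C_i$ along $C_i\cap C_{i+1}$, for $i<j$ only, gives a $V$-string. Choose $x_i\in C_i\cap C_{i+1}$ for $i<j$, and $x_0=x_j\in C_j\cap C_1$. The elements $h_i=x_{i-1}^{-1}x_i\in P_{T_i}$ satisfy $h_1\cdots h_j=1$ in $P$. But in the string this product moves the copy of $x_0$ in $C_1$ to its copy in $C_j$, which is a different point. This is a contradiction. $\square$

**Proposition 2.3.** *For every $k$ there is a group $\Lambda$ of type $(r_k,e_k)_\ell$ with $H_{r_k}(\Lambda;\mathbb F_\ell)\ne0$.*

*Proof.* Apply Lemma 2.2 to $V_k$, and let $\Pi$ be the colimit of the groups $P_S$ for $S\in\mathcal L_k$. The homomorphism $\Pi\to P$ is injective on each $P_S$, so $P_S\cap P_T=P_{S\cap T}$ holds in $\Pi$ too. Let $\Lambda$ be its kernel. Let $\widetilde B$ be the realization of the poset of cosets $gP_S\subseteq\Pi$ with $S\in\mathcal L_k$, and let $\widetilde B_0$ be the subcomplex given by $S\in\mathcal M_k$. The group $\Lambda$ acts freely and cocompactly on both, and their dimensions are at most $r_k$ and $e_k$.

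We claim that $\widetilde B$ is contractible. By [1, Theorems 1.4 and 2.4] it is homotopy equivalent to the nerve $\mathcal N$ of the covering of $\Pi$ by these cosets, and $\mathcal N$ is simply connected because $\Pi$ is the colimit. A set of neighbours of the vertex $P_S$ spans a simplex of its link if and only if their intersections with $P_S$ have a common element. These intersections are special cosets in $P_S\le P$. So by Lemma 2.2 every vertex link is a flag complex in which all cycles of length $4$ or $5$ have a diagonal. A finite-dimensional simply connected complex with this property is systolic, hence contractible [13, Theorem 4.1]. This proves the claim.

The cosets in $\widetilde B_0$ which contain a given $gP_S$ form a copy of $(\mathcal M_k)_{\ge S}$. By Lemma 2.1 ii) and the fibre lemma, $\widetilde B_0$ is $\mathbb Z[1/\ell]$-acyclic.

Finally, embed $\mathcal L_k$ in $\widetilde B$ by $S\mapsto P_S$. By Lemma 2.1 iii) there is a non-zero $r_k$-chain $c$ with coefficients in $\mathbb F_\ell$, all of whose simplices contain the vertex $\varnothing$, and whose boundary lies in $\overline{\mathcal L}_k$. The retractions of Lemma 2.2 give a character $\operatorname{sgn}:P\to\{\pm1\}$ with $\operatorname{sgn}(s_v)=-1$ for all $v$. The chain
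$$\sum_{g\in\Pi/\Lambda}\operatorname{sgn}(g)\,gc$$
in $\widetilde B/\Lambda$ is non-zero, because its summands have no simplex in common. It is a cycle, because every simplex of $\overline{\mathcal L}_k$ is fixed by some $s_v$. As it lies in the top dimension, its homology class is non-zero. $\square$

## 3. Thickenings in small codimension

In this section we prove Theorem B. We use two results of Wall. A *thickening* of a finite connected complex $A$ is a compact manifold of dimension at least $\dim A+3$, whose boundary has the same fundamental group, together with a simple homotopy equivalence from $A$.

**(W1)** If $t\ge6$ and $t\ge2\dim A+3$, every stable PL bundle over $A$ is the stable tangent bundle of a $t$-dimensional thickening. Two $t$-dimensional thickenings with the same stable tangent bundle are PL homeomorphic, compatibly up to homotopy with the maps from $A$ [23, Proposition 5.1].

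**(W2)** Let $(X,Y)$ be a finite Poincaré pair of dimension at least $6$, with $X$ and $Y$ connected and $\pi_1Y\to\pi_1X$ an isomorphism. Then every degree one normal map to $(X,Y)$ is normally bordant to a homotopy equivalence of pairs [25, Theorem 3.3 and §17D].

By a *local system* of pointed spaces or of spectra we mean a homotopy coherent diagram indexed by the space $K$. Constructions with local systems are made fibrewise. Taking homotopy fibres identifies retractive spaces $K\to X\to K$ with local systems of pointed spaces. A spectrum is *$j$-connective* if its homotopy groups vanish in degrees below $j$.

For a local system of spectra $E$, let $C(E)$ be the $\mathbb Z\pi$-chain complex of its homotopy colimit over the universal cover $\widetilde K$. If $F$ corresponds to the retractive space $X$, then $C(\Sigma^\infty F)\simeq C_*(\widetilde X,\widetilde K)$. Since $\widetilde K$ is simply connected, the Serre spectral sequence and the Hurewicz theorem show that a bounded below system $E$ is $j$-connective if and only if $H_iC(E)=0$ for $i<j$.

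The boundary of a thickening determines a local system of spectra which is dual to $K$, in the sense of Klein's dualizing spectrum [14]. To lower the dimension of the thickening we have to desuspend this system. We do so with the classical device of splitting a suspension by power maps (compare [12]).

**Lemma 3.1.** *Let $E$ be a $u$-connective local system of spectra with $u\ge3$, and assume that $E[1/\ell]$ is $v$-connective. Put $\nu=\min\{\ell(u-1),\,2(v-1)\}$. Then there are a local system $F$ of simply connected pointed spaces and a map $\Sigma^\infty F\to E$ whose cofibre is $(\nu+1)$-connective.*

*Proof.* Put $E'=\Sigma^{-1}E$ and $X=\Omega^\infty E'$. Let $\eta:\Sigma^\infty X\to E'$ be the counit and $R$ its fibre. Multiplication by an integer $a$ on $E'$ induces a self-map $\psi^a$ of $X$, and a self-map of the fibre sequence $R\to\Sigma^\infty X\to E'$.

Choose integers $c_1,\dots,c_{\ell-1}$ with $ac_a\equiv-1\pmod\ell$. Then $\sum c_aa\equiv1\pmod\ell$, so after changing $c_1$ by a multiple of $\ell$ we have
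$$\sum_a c_aa=1,\qquad \sum_ac_aa^k\equiv0\pmod\ell\quad\text{for }2\le k\le\ell-1.\tag{1}$$
Using the suspension coordinate, form the self-map $\theta=\sum c_a\,\Sigma\psi^a$ of the local system $\Sigma X$, and let $F$ be its mapping telescope. By the first equation in (1) we have $\Sigma\eta\circ\Sigma^\infty\theta\simeq\Sigma\eta$. So $\Sigma\eta$ extends to a map $\Sigma^\infty F\to E$. Its connectivity can be checked on one fibre.

We use the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ (see [11] and [2]). It is natural in $E'$, its first stage is $\eta$, and its $k$-th layer is $(E'^{\wedge k})_{h\Sigma_k}$. The fibre of the map from $\Sigma^\infty X$ to its $k$-th stage is $(k+1)(u-1)$-connective. Thus $R$ is built from the layers with $k\ge2$, and
$$H_i(R;\mathbb Z[1/\ell])=0\qquad\text{for }i<2(v-1).$$
For $i<\ell(u-1)$ the group $H_i(R;\mathbb F_\ell)$ has a finite natural filtration. Its factors are subquotients of the coinvariants $\big(H_*(E';\mathbb F_\ell)^{\otimes k}\big)_{\Sigma_k}$ with $2\le k\le\ell-1$, and $\psi^a$ acts on these as multiplication by $a^k$. By (1), the operator $\theta_*=\sum c_a\psi^a_*$ is nilpotent on $H_i(R;\mathbb F_\ell)$.

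The operator $\theta_*$ acts on the long exact homology sequence of $R\to\Sigma^\infty X\to E'$, and it is the identity on the homology of $E'$. Take the colimit along $\theta_*$, with coefficients $\mathbb F_\ell$ or $\mathbb Z[1/\ell]$. We find that $\widetilde H_i(F)\to H_i(E)$ is bijective for $i\le\nu$ and surjective for $i=\nu+1$. So the cofibre has no homology with either coefficients in degrees up to $\nu+1$. In degrees up to $\nu$, its integral homology is then an $\ell$-power torsion group without elements of order $\ell$, and so it vanishes. $\square$

The next lemma is an instance of Wall's procedure for realizing chain complexes [24].

**Lemma 3.2.** *In Lemma 3.1, assume also that $C(E)$ is equivalent to a finitely generated free complex $C$ concentrated in degrees $3,\dots,\nu-2$. Then $E\simeq\Sigma^\infty F'$, where $F'$ corresponds to a retractive space $K'$ obtained from $K$ by attaching finitely many cells of dimension at least $3$.*

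*Proof.* Let $Y\supseteq K$ be the retractive space of $F$. Its fundamental group is $\pi$. The map $g:C_*(\widetilde Y,\widetilde K)\to C$ has $(\nu+1)$-connective cofibre. So it has a homotopy section $h$, which induces isomorphisms on homology in degrees below $\nu$.

Let $3\le j\le\nu-2$. Suppose that we have built $K_{j-1}\supseteq K$ with $C_*(\widetilde K_{j-1},\widetilde K)=C_{<j}$, and a map $K_{j-1}\to Y$ relative to $K$ which induces the restriction of $h$. We begin with $K_2=K$. The relative homology $H_i(\widetilde Y,\widetilde K_{j-1})$ vanishes for $i<j$, so
$$\pi_j(Y,K_{j-1})\cong H_j(\widetilde Y,\widetilde K_{j-1})\cong C_j/\partial C_{j+1}.$$
Attach one $j$-cell for each basis element of $C_j$, and extend the map to $Y$ accordingly. The new relative chain complex is $C_{\le j}$. On $C_j$ the new chain map differs from $h$ by boundaries, so it equals $h$ after we change $h$ by a chain homotopy.

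Put $K'=K_{\nu-2}$, with the retraction $K'\to Y\to K$. The composite $\Sigma^\infty F'\to\Sigma^\infty F\to E$ induces the equivalence $gh$ on chain complexes, so it is an equivalence. $\square$

*Proof of Theorem B.* By (W1) choose a thickening $T_0$ of $K$, of large dimension $t-1\ge n$, with stable tangent bundle $\tau$. Put $T=T_0\times[0,1]$ and $k=t-n$. The projection $\partial T\to T_0\simeq K$ has the section $T_0\times\{0\}$, so it defines a local system $F_T$ of pointed spaces. Put $E=\Sigma^{-k}\Sigma^\infty F_T$. By excision and Poincaré duality for $T_0$,
$$C(E)\simeq C_{*+k}(\widetilde T_0,\partial\widetilde T_0)\simeq C^{\,n-1-*}(K;\mathbb Z\pi),$$
where the module structure is twisted by the orientation character.

The last complex is finitely generated and free, and is concentrated in degrees $n-1-d,\dots,n-1$. After inverting $\ell$ it has no homology in degrees below $n-1-e$. So Lemma 3.1 applies with $u=n-1-d\ge3$ and $v=n-1-e$, and the hypotheses give
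$$\nu=\min\{\ell(n-d-2),\ 2(n-e-2)\}\ge n+1 .$$
Lemma 3.2 now provides $K'$ and $F'$ with $\Sigma^\infty\Sigma^kF'\simeq\Sigma^\infty F_T$.

As $K'$ is finite, this stable equivalence is induced by a map $\Sigma^{k+j}F'\to\Sigma^jF_T$ for some $j\ge2$. On fibres this map is a homology isomorphism between simply connected spaces, so it is an equivalence.

Let $(K,K')$ denote the mapping cylinder pair of the retraction $K'\to K$. Multiplying a pair by $(D^i,S^{i-1})$ replaces the homotopy fibre of its inclusion by the join with $S^{i-1}$, that is, by the $i$-fold suspension. We have therefore obtained a homotopy equivalence of pairs
$$f:\big(T\times D^j,\ \partial(T\times D^j)\big)\longrightarrow(K,K')\times(D^{k+j},S^{k+j-1})$$
over $K$. By the Künneth isomorphism, Poincaré–Lefschetz duality for the left-hand side shows that $(K,K')$ is a finite Poincaré pair of dimension $n$. The retraction induces an isomorphism $\pi_1K'\cong\pi$.

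Make the $D^{k+j}$-coordinate of $f$ transverse to $0$. The preimage of $0$ is an $n$-manifold with trivial normal bundle in $T\times D^j$. It maps to $(K,K')$ with degree one, and its stable tangent bundle is the pullback of $\tau$. By (W2) this normal map is normally bordant to a homotopy equivalence, whose source is the required manifold. $\square$

## 4. Joins and the reflection group trick

We now pass from free actions to proper ones. All actions on manifolds are by PL homeomorphisms.

*Proof of Theorem C.* Put $G=H\times\Lambda$, and let $B_0\subseteq B$ be as in the definition of type $(r,e)_\ell$. We may assume that $Z/H$ is a simplicial complex. Put
$$A=Z/H\times B_0\ \subseteq\ K=Z/H\times B .$$

As $n-p\ge2e+1$, the complex $B_0$ embeds in $\mathbb R^{n-p}$. Let $U$ be a regular neighbourhood and let $\widetilde U\simeq\widetilde B_0$ be its $\Lambda$-cover. Then
$$M_1=N\times\widetilde U$$
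is an $n$-manifold on which $G$ acts properly and cocompactly. Let $N_0$ be the part of $\partial N$ where $H$ acts freely, and consider the $(n-1)$-manifold $O=N_0/H\times\operatorname{int}U$. The given map $Z\to N_0$ induces a map $\alpha:A\to O$. Since $U$ is parallelizable, the pullback to $A$ of the stable tangent bundle of $O$ comes from $Z/H$. So it extends to a bundle $\tau$ over $K$.

After inverting $\ell$, the inclusion $C_*(\widetilde B_0)\to C_*(\widetilde B)$ is a chain homotopy equivalence of free $\mathbb Z[1/\ell]\Lambda$-complexes. Hence the cohomology of $K$ with coefficients in any $\mathbb Z[1/\ell]\pi_1K$-module vanishes above degree $z+e$. Also $\dim K\le z+r$. By Theorem B there is a compact $(n-1)$-manifold $M'\simeq K$ with stable tangent bundle $\tau$. Let $\beta:A\to\operatorname{int}M'$ be induced by the inclusion $A\subseteq K$. Let $\widetilde M'\simeq Z\times\widetilde B$ be the $G$-cover, and put
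$$M_2=\widetilde M'\times[0,1].$$

We have $n-1\ge2\dim A+5$, so we may assume that $\alpha$ and $\beta$ are embeddings. Their regular neighbourhoods are thickenings of $A$ with the same stable tangent bundle. By (W1) there is a PL homeomorphism between them which is compatible, up to homotopy, with $\alpha$ and $\beta$. The $G$-covers of $O$ and of $M'$ both pull back to the cover $Z\times\widetilde B_0$ of $A$. So this homeomorphism lifts to a $G$-homeomorphism between codimension zero submanifolds of $\partial M_1$ and of $\widetilde M'\times\{0\}\subseteq\partial M_2$. Gluing along it gives an $n$-manifold $M=M_1\cup M_2$ on which $G$ acts properly and cocompactly.

Since $N$ and $\widetilde B$ are contractible, $M$ has the homotopy type of the homotopy pushout of the two projections
$$\widetilde B_0\longleftarrow Z\times\widetilde B_0\longrightarrow Z,$$
which is the join $Z*\widetilde B_0$. Both factors are connected, so $M$ is simply connected. The reduced homology groups of $Z$ are $\mathbb Z[1/\ell]$-modules, and those of $\widetilde B_0$ are $\ell$-power torsion groups. All their tensor and torsion products vanish, so $M$ is acyclic by the Künneth theorem. Hence $M$ is contractible. $\square$

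To remove the boundary we use the equivariant form of Davis' reflection group trick, as in [10].

**Lemma 4.1.** *Let $G$ be a virtually torsion-free group acting properly and cocompactly on a contractible $n$-manifold $M$, with $n\ge4$. Then $G$ embeds in a virtually torsion-free group $\Gamma$ which acts properly and cocompactly on $\mathbb R^{n+1}$. If $\underline EG$ has a cocompact model, then so does $\underline E\Gamma$.*

*Proof.* Let $L$ be the barycentric subdivision of a $G$-invariant triangulation of $\partial M$, and let $W$ be the right-angled Coxeter group with nerve $L$. Reflect $M$ in the cells dual to the vertices of $L$. The result is a contractible $n$-manifold $\mathcal U$ without boundary, on which $W\rtimes G$ acts properly and cocompactly ([9, §11.1], [10]). Put $\Gamma=(W\rtimes G)\times\mathbb Z$. It acts properly and cocompactly on $\mathcal U\times\mathbb R$. By Stallings' theorem [22], a product of two contractible open manifolds of positive dimension is PL homeomorphic to Euclidean space if its dimension is at least $5$. So $\mathcal U\times\mathbb R\cong\mathbb R^{n+1}$.

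Colouring each vertex of $L$ by the dimension of the corresponding simplex defines a $G$-invariant homomorphism $W\to(\mathbb Z/2)^n$. Its kernel $W'$ is torsion-free. If $G'\le G$ is torsion-free of finite index, then so is $(W'\rtimes G')\times\mathbb Z\le\Gamma$.

Let $X$ be a cocompact model for $\underline EG$. The Davis complex of $W$ is a union of copies of the cone on $L$. It is a complete CAT(0) space, so every finite subgroup of $W\rtimes G$ has a contractible fixed point set in it. Replace each cone by the mapping cylinder of a cellular $G$-map $L\to X$. We obtain a cocompact $(W\rtimes G)$-complex with finite stabilizers, which maps to the Davis complex by collapsing the copies of $X$. On the fixed point set of a finite subgroup this map collapses disjoint contractible subcomplexes, so it is a homotopy equivalence. The product of the new complex with $\mathbb R$ is a cocompact model for $\underline E\Gamma$. $\square$

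## 5. Virtual Poincaré duality groups of large Bredon dimension

In this section we prove Theorem A. For a $G$-complex $X$, let $X^{\mathrm{sing}}$ be the set of points with non-trivial stabilizer.

Suppose that $G$ is virtually torsion-free and $X$ is a model for $\underline EG$. Then $C_*(X,X^{\mathrm{sing}})$ is a free resolution of the suspended augmented chain complex of the poset of non-trivial finite subgroups, and its projective dimension is at most $\underline{\mathrm{cd}}\,G$ ([8], [18, Theorem A]). In particular, for any subgroup $G'\le G$,
$$H_j(X/G',X^{\mathrm{sing}}/G';\mathbb F_\ell)\ne0\quad\Longrightarrow\quad\underline{\mathrm{cd}}\,G\ge j.\tag{2}$$

**Example 5.1** (Leary and Petrosyan [16, Sections 3 and 5]). Let $L$ be the barycentric subdivision of the 2-skeleton of the Poincaré dodecahedral space. It is an acyclic flag 2-complex, on which $A_5$ acts with singular set the 1-skeleton $L^{(1)}$. Let $W_L$ be the right-angled Coxeter group with nerve $L$, and put $G_1=W_L\rtimes A_5$. This group is virtually torsion-free, and the Davis complex $X_1$ is a cocompact 3-dimensional model for $\underline EG_1$. The points with non-trivial stabilizer in $W_L$ form an acyclic $G_1$-invariant subcomplex $Y$ of dimension $2$. If $CL$ denotes the cone on $L$, then
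$$(X_1/W_L,\ X_1^{\mathrm{sing}}/W_L)=(CL,\ L\cup CL^{(1)}).$$
The relative cells of this pair are the cones on the triangles of $L$. So it has non-zero homology in degree $3$ over every field.

The action on $Y$ is not free. The next lemma allows us to make the action on any power of $Y$ free, at the cost of two dimensions.

**Lemma 5.2.** *Let $Q$ be a finite group of order prime to $\ell$. Then $Q\times\mathbb Z$ acts freely and cocompactly on an $\mathbb F_\ell$-acyclic 2-complex.*

*Proof.* Let $\Theta$ be a finite connected graph with a free $Q$-action. By Maschke's theorem there is a $Q$-linear projection $\lambda$ of $C_1(\Theta;\mathbb F_\ell)$ onto the cycles. For one edge $x$ in each orbit, choose an edge path with the same endpoints as $x$ which represents the chain $x-\lambda(x)$. This is possible because every cycle modulo $\ell$ is represented by a loop at the initial vertex of $x$. These paths define a $Q$-map $\Theta\to\Theta$ which induces zero on $H_1(\Theta;\mathbb F_\ell)$. Its doubly infinite mapping telescope is the required complex. $\square$

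*Proof of Theorem A.* We first fix some data which do not depend on $n$. Let $G_1'$ be a torsion-free normal subgroup of finite index in the group $G_1$ of Example 5.1, and put $Q=G_1/G_1'$. After subdivision, $X_1/G_1'$ is a finite simplicial $Q$-complex. Realize it in the permutation representation on its vertices and take an invariant regular neighbourhood. The universal cover $N_1\supseteq X_1$ of this neighbourhood is a contractible manifold on which $G_1$ acts properly and cocompactly.

Let $\Delta$ be the cube $[-1,1]^{3|Q|}$ in the sum of three regular representations of $Q$. The fixed subspaces of non-trivial elements have codimension at least $3$. So the set $\Delta_0$ of interior points with trivial stabilizer is simply connected.

Put $a=\dim N_1+\dim\Delta$, and note that $a\ge2$. Choose a prime $\ell\ge4a+7$ which does not divide $|Q|$. By Proposition 2.3 there is a group $\Lambda_1$ of type $(r',e')_\ell$, with $r'\ge4e'$ and $r'>0$, such that $H_{r'}(\Lambda_1;\mathbb F_\ell)\neq0$.

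Now let $n$ be large, and let $m$ be the greatest multiple of $r'$ with
$$\left(2a+\tfrac52\right)m\le n .$$
Put
$$H=G_1^m\times\mathbb Z,\qquad\Lambda=\Lambda_1^{\,2am/r'},\qquad G=H\times\Lambda .$$
By the Künneth theorem, $\Lambda$ is of type $(r,e)_\ell$ with $r=2am$ and $e\le am/2$, and $H_r(\Lambda;\mathbb F_\ell)\ne0$.

*The manifold.* The group $H$ acts properly and cocompactly on the contractible manifold
$$N=N_1^m\times\Delta^m\times\mathbb R\times[0,1],$$
of dimension $p=am+2$, where it acts on $\Delta^m\times\mathbb R$ through $Q^m\times\mathbb Z$. Let $\mathcal T$ be the 2-complex given by Lemma 5.2 for the group $Q^m$, and let $H$ act diagonally on
$$Z=Y^m\times\mathcal T .$$
This complex is cocompact and $\mathbb F_\ell$-acyclic, of dimension $z=2m+2$. Its stabilizers are finite subgroups of $(G_1')^m$, so the action is free. For the same reason $H$ acts freely on
$$N_1^m\times\Delta_0^m\times\mathbb R\times\{0\}\subseteq\partial N .$$
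As $\mathcal T$ is a free 2-dimensional complex and $\Delta_0^m\times\mathbb R$ is simply connected, there is a $(Q^m\times\mathbb Z)$-map $\mathcal T\to\Delta_0^m\times\mathbb R$. Together with the inclusion $Y^m\subseteq N_1^m$, it gives an $H$-map from $Z$ to the free part of $\partial N$.

We check the inequalities of Theorem C. We have
$$p+2e+1\le2am+3,\qquad 2(z+e)+6\le(a+4)m+10,\qquad z+r+5=(2a+2)m+7 .$$
For large $m$ all three are at most $(2a+\frac52)m\le n$. The expression $\ell(n-z-r-3)-n$ increases with $n$, so for large $m$ it is at least
$$(4a+7)\left(\tfrac m2-5\right)-\left(2a+\tfrac52\right)m=m-5(4a+7)\ \ge\ 0 .$$
Hence $G$ acts properly and cocompactly on a contractible $n$-manifold.

*The lower bound.* Let $B$ be the finite classifying space of $\Lambda$. Then $X=X_1^m\times\mathbb R\times\widetilde B$ is a cocompact model for $\underline EG$. A point of $X$ is singular if and only if one of its first $m$ coordinates is. So for $G'=W_L^m\times\mathbb Z\times\Lambda$ we have
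$$(X/G',\ X^{\mathrm{sing}}/G')=(CL,\ L\cup CL^{(1)})^m\times S^1\times B .$$
By the Künneth theorem this pair has non-zero $\mathbb F_\ell$-homology in degree $3m+1+r$. By (2),
$$\underline{\mathrm{cd}}\,G\ge(2a+3)m+1 .$$

By Lemma 4.1, $G$ embeds in a virtually torsion-free group $\Gamma$ which acts properly and cocompactly on $\mathbb R^{n+1}$ and has a cocompact model for $\underline E\Gamma$. As $G$ is a subgroup, $\underline{\mathrm{cd}}\,\Gamma\ge\underline{\mathrm{cd}}\,G$. When $n\to\infty$,
$$\frac{(2a+3)m+1}{n+1}\ \longrightarrow\ \frac{2a+3}{2a+\frac52}=1+\frac1{4a+5}.$$
So the theorem holds with $\varepsilon=1/(4a+6)$. $\square$

**Remark 5.3.** We have not tried to optimize the constants, and the first dimension in which the proof gives an example is very large. The groups $\Gamma$ contain $\mathbb Z^2$, so the construction says nothing about hyperbolic virtual Poincaré duality groups.
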